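\documentclass[a4paper]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage, enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{thm}[proposition]{Theorem}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{problem}[proposition]{Problem}

\newcommand{\la}{\lambda}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\rim}{\operatorname{rim}}

\title{A geometric formula for the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

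\begin{document}
\maketitle

\begin{abstract}
We determine the threshold for uniform percolation on an arbitrary weighted graph up to a universal constant factor. It is the best constant in an inequality between the packing numbers of a metric and the total length of the edges. We deduce a necessary and sufficient condition for long range percolation on a countable group to have a phase transition. In particular a logarithmic isoperimetric inequality does not suffice, which answers a question of Georgakopoulos \& Haslegrave.
\end{abstract}

\section{Introduction}

We determine, up to a universal constant factor, how large the parameter of Bernoulli percolation must be for every vertex to have a good chance of lying in an infinite cluster. We assume no symmetry, and no bounds on the degrees or edge weights. As a consequence we identify the measures on countable groups for which long range percolation has a phase transition.
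\medskip

A \emph{network} is a countable set $V$ together with a weight $J(xy)\geq 0$ for each unordered pair, or \emph{edge}, $xy$ of distinct vertices, such that $\sum_yJ(xy)<\infty$ for every $x$. Write $\partial S$ for the set of edges with exactly one end in $S$, and $\abs{\partial S}$ for their total weight. Under $\PP_\la$ each edge $e$ is open with probability $1-\ee^{-\la J(e)}$, independently. The \emph{uniform threshold} of an infinite network is
\[\la_*:=\inf\{\la \mid \PP_\la(x\lr\infty)\geq 1/2\text{ for every }x\in V\}\,.\]

The problem of deciding from the geometry of a graph whether it percolates was raised by Benjamini \& Schramm \cite{BS}, and several sufficient conditions are now known. Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} settled the case of transitive graphs of bounded degree. Easo, Severo and Tassion \cite{EST} proved that uniform transience suffices. Hartarsky, Severo and Teixeira \cite{HST}, building on an AI-generated proof for unweighted graphs, recently showed that
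\begin{equation}\label{hst}
\la_*\leq C\sum_{k\geq0}\frac1{\psi(2^k)}\,,\qquad\text{where }\psi(n):=\inf\{\abs{\partial S} \mid n\leq\abs S\leq 2n\}\,.
\end{equation}
In the other direction, it is proved in \cite{EST} that an unweighted graph has $\la_*<\infty$ exactly when the number of minimal cutsets of size $n$ around a vertex is uniformly at most exponential in $n$. This leaves the question of which graphs obey such a bound; moreover, counting cutsets does not work for networks with small weights \cite[Section 1.3]{HST}.

Our answer is in terms of metrics. Call a pseudometric $d$ on $V$ \emph{admissible} if it is not identically zero, but vanishes on all pairs of vertices outside some finite set. Let $N_d(r)+1$ be the largest size of a set of vertices with all pairwise distances greater than $r$, and put
\[D(d):=\int_0^\infty N_d(r)\,\mathrm dr\,,\qquad J(d):=\sum_{xy}J(xy)\,d(x,y)\,,\qquad \gamma:=\sup_{d\text{ admissible}}\frac{D(d)}{J(d)}\in(0,\infty]\,.\]

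\begin{thm}\label{main}
There are universal constants $c,C>0$ such that every infinite network satisfies
\[c\gamma\leq\la_*\leq C\gamma\,.\]
More precisely,
\begin{enumerate}[(a)]
\item $\inf_x\PP_\la(x\lr\infty)\leq C\la/\gamma$ for every $\la$;
\item if $\la\geq C\gamma$, then $\PP_\la(A\nlr\infty)\leq\ee^{-\la\kappa(A)/8}$ for every finite non-empty $A\subset V$, where $\kappa(A)$ is the infimum of $\abs{\partial S}$ over finite sets $S\supseteq A$.
\end{enumerate}
\end{thm}

The same holds for finite networks, with any fixed vertex in the role of $\infty$. To see the idea, consider a path with $n$ edges of weight $1$, which needs $\la$ of order $\log n$ to be connected. Its graph metric has $J(d)=n$ and $D(d)\sim n\log n$. The content of the theorem is that a metric of this kind can always be found to explain a failure to percolate.

Linear programming duality turns this into a condition that can be verified by a construction. Let $\rho$ be the infimum of the numbers $t$ with the following property.
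\begin{equation}\label{paths}
\begin{minipage}[c]{0.88\linewidth}
For every finite sequence $x_1,\ldots,x_n$ of distinct vertices there are random paths $P_1,\ldots,P_n$, with $P_i$ leading from $x_i$ to a vertex outside $\{x_i,\ldots,x_n\}$, such that the expected number of paths using any edge $e$ is at most $tJ(e)$.
\end{minipage}
\end{equation}

\begin{cor}\label{corpaths}
The ratio of $\la_*$ and $\rho$ is bounded above and below by universal constants. In particular, an infinite locally finite graph satisfies $\inf_x\PP_p(x\lr\infty)>0$ for some $p<1$ if and only if \eqref{paths} holds for some $t<\infty$, where $J$ is the indicator of its edge set.
\end{cor}

\subsection{Percolation on groups}\label{introgroups}

Let $\mu$ be a \emph{generating measure} on a countably infinite group $\Gamma$, that is, a symmetric probability measure whose support generates $\Gamma$, and take $J(xy)=\mu(x^{-1}y)$. Write $\lc$ for the usual critical point. The mean-field bound $\PP_\la(x\lr\infty)\geq1-\lc/\la$ of \cite{AB} and \cite[Theorem 1.1]{DCT}, whose proof in \cite{DCT} uses only that $J$ is invariant and summable, gives $\lc\leq\la_*\leq2\lc$. So here Theorem~\ref{main} determines $\lc$ itself.

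Georgakopoulos \& Haslegrave \cite{GH} studied this model on $\bigoplus_{i\in\mathbb N}\z_b$, and asked for a general method of locating the border between $\lc<\infty$ and $\lc=\infty$. Two of their specific questions have since been answered: every infinite group carries some $\mu$ with $\lc<\infty$ \cite{XZ,Hut}, and by \eqref{hst} isoperimetric dimension greater than $1$ implies $\lc<\infty$. The border itself has been studied mainly in two examples. On $\z$ it lies at $\mu(n)\asymp n^{-2}$ \cite{NS,AN}; see \cite{WLCY} for Ising chains with arbitrary couplings. For hierarchical measures on $\bigoplus\z_b$ see \cite{DG,GH}, and \cite{Dys} for the Ising model. In both examples there are percolating measures for which the sum in \eqref{hst} diverges.

We show that on any group there are just two obstructions, one generalising each example. A \emph{length function} is a map $L:\Gamma\to[0,\infty)$ with $L(1)=0$, $L(g^{-1})=L(g)$ and $L(gh)\leq L(g)+L(h)$. Write $B(r):=\{g\mid L(g)\leq r\}$ and, with the convention $1/\infty=0$,
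\[I(L):=\int_0^\infty\frac{\mathrm dr}{\abs{B(r)}}\,,\qquad\mu(L):=\sum_g\mu(g)L(g)\,.\]
Define
\[\alpha:=\sup_L\frac{I(L)}{\mu(L)}\,,\qquad\sigma:=\sup_{H_1<\cdots<H_n}\frac{\log(n+1)}{\max_i\abs{\partial H_i}}\,,\]
where $L$ ranges over length functions with $0<\mu(L)<\infty$, and the second supremum is over strictly increasing chains of finite subgroups of all lengths $n\geq1$.

\begin{thm}\label{groups}
There are universal constants $c,C>0$ such that every generating measure on a countably infinite group satisfies $c(\alpha+\sigma)\leq\lc\leq C(\alpha+\sigma)$.
\end{thm}

We give two applications. The first says how heavy a tail forces a phase transition. Let $\tau(n):=\inf\{\mu(\Gamma\setminus F)\mid\abs F\leq n\}$.

\begin{cor}\label{tails}
We have $\lc<\infty$ if either
\begin{enumerate}[(a)]
\item $\liminf_n n\tau(n)/\log\log n>0$; or
\item $\liminf_n n\tau(n)>0$ and the finite subgroups of $\Gamma$ have bounded order.
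\end{enumerate}
\end{cor}

Part (b) extends the theorem of Newman \& Schulman \cite{NS} from $\z$ to all torsion-free groups, and its rate is optimal by \cite{AN}. The rate in (a), which in the hierarchical setting goes back to Dyson \cite{Dys}, is optimal by \cite[Theorem 4.2(b)]{GH}. The second application answers \cite[Problem 8.4]{GH} in the negative.

\begin{cor}\label{counter}
There is a generating measure on $\z\times\bigoplus_{i\in\mathbb N}\z_2$ with $\lc=\infty$ such that $\abs{\partial S}>c\log\abs S$ for some $c>0$ and all finite non-empty $S$.
\end{cor}

Since the measure $\mu(n)\asymp n^{-2}$ on $\z$ has logarithmic isoperimetric profile and does percolate, a larger profile need not make percolation possible, even among abelian groups.

\subsection{Outline of the paper}
Section~\ref{secprelim} reduces matters to finite networks and compares $\gamma$ with $\rho$. Section~\ref{secmain} contains the two bounds of Theorem~\ref{main}. For the lower bound we turn a metric into a random set which has small boundary but is hard to predict, and show that percolation rules out such sets. For the upper bound we turn the law of a closed cut into a metric, and use this metric to split the cut into contours that can be counted. The splitting (Proposition~\ref{decomp}) is carried out in Section~\ref{seccontours}. The results on groups are proved in Section~\ref{secgroups}.

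\section{Networks, metrics and paths}\label{secprelim}

\subsection{Some notation}\label{secnotation}
We write $X\lesssim Y$ if $X\leq CY$ for a universal constant $C$; we make no attempt to optimise constants. Balls are closed. A set \emph{separates} two points if it contains exactly one of them.

A finite network will always have a distinguished \emph{root} $o$, and its parameter $\gamma$ is defined as above. Given an infinite network and a finite non-empty $\Lambda\subset V$, let $V_\Lambda$ be the finite network obtained by identifying $V\setminus\Lambda$ to a single root and adding the weights of parallel edges. Then $\gamma$ is the supremum of the corresponding parameters of the networks $V_\Lambda$. Also, for finite $A$, the probability that $A\lr o$ in $V_\Lambda$ decreases to $\PP_\la(A\lr\infty)$ as $\Lambda$ increases to $V$.

The example of the path will be used in the following form.

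\begin{lem}\label{stairs}
Let $S_1,\ldots,S_m$ be finite sets of vertices, $m\geq 1$, such that $h:=\sum_i\one_{S_i}$ takes each of the values $0,\ldots,m$. Then $\log(m+1)\leq2\gamma\max_i\abs{\partial S_i}$.
\end{lem}
\begin{proof}
Let $d(x,y):=\abs{h(x)-h(y)}$. Then $J(d)\leq\sum_i\abs{\partial S_i}$. For integers $1\leq j\leq m$ and $r<j$ we have $N_d(r)\geq\lfloor m/j\rfloor\geq m/(2j)$, so $D(d)\geq\frac m2\log(m+1)$.
\end{proof}
In particular $\gamma\abs{\partial S}\geq1/3$ for every finite set $S\neq\varnothing,V$.

\subsection{The two parameters and their relationship}
Corollary~\ref{corpaths} follows from Theorem~\ref{main} and the next result.

\begin{proposition}
Every infinite network satisfies $\gamma/2\leq\rho\leq\gamma$.
\end{proposition}
\begin{proof}
Fix a sequence, let $\Lambda=\{x_1,\ldots,x_n\}$, and work in $V_\Lambda$. For a pseudometric $d$ put $\delta_i:=d(x_i,\{o,x_1,\ldots,x_{i-1}\})$. By linear programming duality for multicommodity flows, the paths in \eqref{paths} exist if and only if $\sum_i\delta_i\leq tJ(d)$ for every $d$. Now $\sum_i\delta_i=\int_0^\infty\abs{\{i\mid\delta_i>r\}}\,\mathrm dr$. The vertices with $\delta_i>r$, together with $o$, are pairwise more than $r$ apart, so $\sum_i\delta_i\leq D(d)$. Conversely, given $d$, order $\Lambda$ so that each $\delta_i$ in turn is as large as possible. Then the balls of radius $r$ around the same vertices cover $V_\Lambda$, so $\abs{\{i\mid\delta_i>r\}}\geq N_d(2r)$ and $\sum_i\delta_i\geq D(d)/2$.
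\end{proof}
\begin{rem}
The sum $\sum_i\delta_i$ is the cost of the greedy algorithm for the online Steiner tree problem \cite{IW}.
\end{rem}

\section{The threshold of a network}\label{secmain}

In this section and the next, $(V,J)$ is a finite network with root $o$. By Section~\ref{secnotation}, Propositions~\ref{lower} and~\ref{upper} below imply parts (a) and (b) of Theorem~\ref{main}. These in turn give the bounds on $\la_*$, as $\gamma\kappa(A)\geq1/3$.

\subsection{Lower bound}

\begin{proposition}\label{lower}
If $\PP_\la(x\lr o)\geq\theta$ for every $x$, then $\theta D(d)\lesssim\la J(d)$ for every pseudometric $d$.
\end{proposition}

We need a random set $T$ with small boundary, whose restriction to a large random set $Z$ behaves like a sequence of fair coin tosses.

\begin{lem}\label{coins}
For every pseudometric $d$ on $V$ of diameter at most $1$ there are jointly distributed random sets $T,Z\subseteq V\setminus\{o\}$ such that
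\begin{enumerate}[(i)]
\item $\PP(T\text{ separates }x,y)\lesssim d(x,y)$ for all $x,y$;
\item $D(d)\lesssim\EE\abs Z$;
\item $\EE\bigl(2^{\abs Z}\one\{U\cap Z=T\cap Z\}\bigr)=1$ for every fixed $U\subseteq V\setminus\{o\}$.
\end{enumerate}
\end{lem}

We first show how this gives the proposition.

\begin{proof}[Proof of Proposition~\ref{lower}]
Scale $d$ to have diameter at most $1$. Let $\nu$ be the Ising measure on subsets $U$ of $V\setminus\{o\}$, with $\nu(U)$ proportional to $\ee^{-2\la\abs{\partial U}}$. We use some standard facts about it \cite[Chapters 1--3]{Gri}. By the Edwards--Sokal coupling, $2\nu(x\notin U)-1$ is the probability that $x\lr o$ in the random-cluster model with $q=2$ and $p_e=1-\ee^{-2\la J(e)}$. In that model, whatever the states of the other edges, $e$ is open with probability at least $p_e/(2-p_e)\geq1-\ee^{-\la J(e)}$. So it dominates $\PP_\la$, and $\nu(x\notin U)\geq(1+\theta)/2$.

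For fixed $T$ and $Z$, the bijection $U\mapsto U\sd T$ increases $\abs{\partial U}$ by at most $\abs{\partial T}$. Together with the FKG inequality this gives
\[\nu(U\cap Z=T\cap Z)\geq\ee^{-2\la\abs{\partial T}}\nu(U\cap Z=\varnothing)\geq\ee^{-2\la\abs{\partial T}}\Bigl(\frac{1+\theta}2\Bigr)^{\abs Z}\,.\]
Now take $T,Z$ from Lemma~\ref{coins}. Averaging (iii) with respect to $\nu$, we get $\EE\bigl(\ee^{-2\la\abs{\partial T}}(1+\theta)^{\abs Z}\bigr)\leq1$. By Jensen's inequality $\log(1+\theta)\,\EE\abs Z\leq2\la\,\EE\abs{\partial T}$, and (i) and (ii) finish the proof.
\end{proof}

Call a set \emph{$s$-connected} if any two of its points are joined by a sequence of its points with consecutive distances at most $s$, and define \emph{$s$-components} accordingly. Write $\osc(f,S):=\max_Sf-\min_Sf$. The set $T$ will be a level set of a function $f$, with the level chosen independently in different components of each strip $f^{-1}([t,t+s))$. This is in the spirit of the construction of Cheeger \& Kleiner \cite{CK}, who assume that all such components are small. We show that in every metric space, $f$ can be chosen so that there are many components on average over scales.

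\begin{lem}\label{light}
Let $b=4000$ and $s_k=b^{-k}$. If $d$ has diameter at most $1$, there are a function $f:V\to[0,1/4]$ and sets $Y_k\subseteq V\setminus\{o\}$, $k\geq1$, such that
\begin{enumerate}[(i)]
\item $\abs{f(x)-f(y)}\leq2s_k$ whenever $d(x,y)\leq s_k$;
\item no $s_k$-connected set $S$ with $\osc(f,S)\leq s_k$ contains two points of $Y_k\cup\{o\}$;
\item $D(d)\leq2b^2\sum_ks_k\abs{Y_k}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $k\geq0$, let $A_k$ be a set of $N_d(s_k)+1$ points which are pairwise more than $s_k$ apart. Starting from $f_0=0$ we define functions $f_k$ satisfying
\begin{equation}\label{lip}
\abs{f_k(x)-f_k(y)}\leq d(x,y)\quad\text{whenever }d(x,y)\leq s_k\,.
\end{equation}
Given $f_k$, put $s=s_{k+1}$ and $R=s_k/4=1000s$. For $a\in A_k$ let $C_a$ be the $s$-component of $a$ in the ball $B(a,R)$; these sets are disjoint. If $\osc(f_k,C_a)<R/4$, put
\[f_{k+1}(x):=\max\{f_k(x),\,f_k(a)+R/2-d(a,x)\}\qquad\text{for }x\in C_a\,.\]
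Everywhere else put $f_{k+1}=f_k$. Values increase by at most $3R/4$, and only at points of $C_a$ with $d(a,x)<3R/4$. Every point within distance $s$ of such a point is also in $C_a$. Since $d(a,\cdot)$ is $1$-Lipschitz, \eqref{lip} holds for $k+1$. The limit $f$ satisfies $0\leq f-f_k\leq s_k/4$, which gives (i).

Fix $k$ again, with $s,R,C_a$ as above. Let $P(x)$ be the $s$-component of $x$ in $\{y\mid\abs{f(y)-f(x)}\leq s\}$. Call $a\in A_k$ \emph{good} if $P(x)\subseteq B(a,2R)$ for some $x\in C_a$. Let $Y_{k+1}$ consist of one such $x$ for each good $a$ with $o\notin B(a,2R)$. The balls $B(a,2R)$ are disjoint, so (ii) holds, and at most one good $a$ is left out.

Suppose $a$ is not good. Then $P(a)$ leaves $B(a,R)$, so $C_a$ contains a point $z$ with $d(a,z)>R-s$. It follows that $\osc(f_{k+1},C_a)\geq R/4$: either this held for $f_k$ and nothing was changed, or $f_{k+1}(a)-f_{k+1}(z)=f_k(a)+R/2-f_k(z)>R/4$. Hence $\osc(f,C_a)\geq249s$. By (i), consecutive values of $f$ on $C_a$ differ by at most $2s$, so there are $40$ points $x\in C_a$ whose values pairwise differ by more than $4s$. For each of them, $P(x)$ is $s$-connected and leads from $B(a,R)$ out of $B(a,2R)$. So $P(x)$ contains $400$ points of $B(a,2R-s)$ whose distances from $a$ pairwise differ by more than $s$. Points obtained from different $x$ have values of $f$ more than $2s$ apart, and so are more than $s$ apart by (i). Points obtained from different $a$ are also more than $s$ apart.

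We obtain $4b$ points for each $a$ that is not good, so the number of such $a$ is at most $\lfloor(N_d(s)+1)/(4b)\rfloor\leq N_d(s)/(2b)$. Therefore
\[\abs{Y_{k+1}}\geq N_d(s_k)-\frac{N_d(s_{k+1})}{2b}\,.\]
Multiplying by $s_k=bs_{k+1}$ and summing, we get $b\sum_ks_k\abs{Y_k}\geq\frac12\sum_ks_kN_d(s_k)\geq D(d)/(2b)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{coins}]
Take $f$ and $Y_k$ from Lemma~\ref{light}. Let $g=f+u$ with $u$ uniform on $[0,1/2]$, and expand $g(x)=\sum_{k\geq0}g_k(x)s_{k+1}$ in base $b$. A \emph{$k$-piece} is an $s_k$-component of the set of points having given values of $g_0,\ldots,g_{k-1}$. By Lemma~\ref{light}(ii), for $k\geq1$ it contains at most one point of $Y_k\cup\{o\}$.

Given $u$, assign to each $k$-piece, for each $k$, an independent uniform digit from $\{0,\ldots,b-1\}$. Let $\xi_k(x)$ be the digit of the $k$-piece containing $x$. Then $t(x):=\sum_k\xi_k(x)s_{k+1}$ is uniform on $[0,1]$ and independent of $u$. Let $k(x)$ be the first $k$ with $\xi_k(x)\neq g_k(x)$. Colour $x$ red if $\xi_{k(x)}(x)<g_{k(x)}(x)$, which almost surely means that $t(x)<g(x)$, and blue otherwise. Let $T$ be the set of points coloured differently from $o$.

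For (i), suppose that $d(x,y)\leq s_k$ and that $x,y$ have different colours. The probability that $k(x),k(y)\geq k$ is at most $s_k$. Suppose instead that $k(x)<k$ and $k(x)\leq k(y)$. By induction $x$ and $y$ are in the same $i$-piece for every $i\leq k(x)$, since for $i<k(x)$ this implies $g_i(x)=\xi_i(x)=\xi_i(y)=g_i(y)$. So $x$ is red exactly when $t(y)<g(x)$, and thus $t(y)$ lies between $g(x)$ and $g(y)$. This has probability at most $2s_k$. Allowing for the symmetric case, $T$ separates $x,y$ with probability at most $5s_k$. Optimising over $k$ gives the bound $5b\,d(x,y)$.

Put $y$ in $Z$ if, for $k=k(y)$, we have $y\in Y_k$, $1\leq g_k(y)\leq b-2$ and $\xi_k(y)=g_k(y)\pm1$. For $k\geq1$ the digit $g_k(y)$ is uniform, so $\EE\abs Z=\frac{b-2}b\cdot\frac2b\sum_ks_k\abs{Y_k}$, giving (ii).

For (iii), condition on $u$ and on the digits of all pieces containing $o$. Reveal the other digits one by one, in increasing order of $k$. Each step can add at most one point $y$ to the known part $Z'$ of $Z$. When it can, exactly two values of the digit do so, and they give $y$ opposite colours. Hence $2^{\abs{Z'}}\one\{U\cap Z'=T\cap Z'\}$ is a bounded martingale starting at $1$.
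\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{upper}
There is a universal $C$ with the following property. Let $\varnothing\neq A\subseteq V\setminus\{o\}$, and let $\kappa$ be the minimum of $\abs{\partial S}$ over $A\subseteq S\subseteq V\setminus\{o\}$. If $\la\geq C\gamma$ then $\PP_\la(A\nlr o)\leq\ee^{-\la\kappa/8}$.
\end{proposition}

The geometric input is the following result, which we prove in Section~\ref{seccontours}. Note that $\mathcal S$ and $w$ depend on the law of $T$, but are not random.

\begin{proposition}\label{decomp}
There is a universal $C_1$ with the following property. Suppose $\gamma<\infty$, and let $T$ be any random subset of $V\setminus\{o\}$. Then there are a family $\mathcal S$ of subsets of $V\setminus\{o\}$ and a function $w:\mathcal S\to[1,\infty)$ such that
\begin{enumerate}[(i)]
\item $\sum_{S\in\mathcal S,\,S\ni x}\ee^{-w(S)}\leq1$ for every $x$;
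\item $\EE\|T\|\leq C_1\gamma\,\EE\abs{\partial T}$, where $\|T\|$ is the minimum of $\sum_jw(S_j)$ over representations $T=S_1\sd\cdots\sd S_n$ with $S_j\in\mathcal S$.
\end{enumerate}
\end{proposition}

Like \cite{HST}, we work with a closed cut of minimum weight. We try to find a closed cut by repeatedly correcting a guess, using open edges as counterexamples, as in learning from equivalence queries \cite{Ang,Lit}.

\begin{proof}[Proof of Proposition~\ref{upper}]
Call $S$ a \emph{barrier} if $A\subseteq S\subseteq V\setminus\{o\}$ and every edge of $\partial S$ is closed. When $A\nlr o$, let $T$ be a barrier minimising $\abs{\partial T}$, with ties broken by a fixed rule. Fix $m\geq\kappa$ such that the event $E_m=\{A\nlr o,\ m\leq\abs{\partial T}<2m\}$ has positive probability. Apply Proposition~\ref{decomp} to the law of $T$ given $E_m$, and put $M=4C_1\gamma m$. By Markov's inequality, $E'_m:=E_m\cap\{\|T\|\leq M\}$ has probability at least $\PP_\la(E_m)/2$.

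Starting from $U=\varnothing$, repeat the following steps, using independent extra randomness.
\begin{enumerate}[1.]
\item If $A\not\subseteq U$, let $x$ be the first vertex of $A\setminus U$ in some fixed order. Otherwise inspect the edges of $\partial U$ in a fixed order until an open one is found, and let $x$ be a uniformly random end of it. If there is no such edge, \emph{halt}.
\item Choose a set $S\in\mathcal S$ containing $x$, each with probability $\ee^{-w(S)}$, and replace $U$ by $U\sd S$. With the remaining probability, give up.
\end{enumerate}
Let $F$ be the event that the procedure halts after at most $M$ replacements, with $\abs{\partial U}\geq m$.

Fix a configuration in $E'_m$, and write $T=S_1\sd\cdots\sd S_n$ with $n\leq\sum_jw(S_j)\leq M$. Suppose that $U$ is the symmetric difference of some of the $S_j$, which we call used. If step 1 does not halt, then $x\in U\sd T$ with probability at least $1/2$, because $A\subseteq T$ and no open edge is in $\partial T$. In that case $x$ lies in an unused $S_j$, which step 2 chooses with probability $\ee^{-w(S_j)}$. If all the $S_j$ are used then $U=T$ and we halt. By induction on the number of unused sets, we halt after at most $n$ replacements with probability at least $\prod_j\frac12\ee^{-w(S_j)}\geq(2\ee)^{-M}$. On halting $U$ is a barrier, so $\abs{\partial U}\geq m$ by the minimality of $T$. Thus
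\[\PP(F)\geq\tfrac12(2\ee)^{-M}\PP_\la(E_m)\,.\]

Now fix the extra randomness instead. Let $W$ be the total weight of the closed edges found so far, and $N$ the number of open ones, counting each edge once. Inspecting a new edge $e$ multiplies $\ee^{\la W/2}2^{-N}$ by a factor with mean $z+(1-z^2)/2\leq1$, where $z=\ee^{-\la J(e)/2}$. So this quantity is a supermartingale. On $F$ we finish with $W\geq m$ and $N\leq M$, and hence $\PP(F)\leq2^M\ee^{-\la m/2}$.

Comparing the two bounds, $\PP_\la(E_m)\leq2(4\ee)^M\ee^{-\la m/2}\leq2\ee^{-\la m/4}$ if $C$ is large. Summing over $m=\kappa,2\kappa,4\kappa,\ldots$ gives the result, since $\la\kappa\geq C/3$.
\end{proof}

\section{Proof of Proposition~\ref{decomp}}\label{seccontours}

Let $d(x,y)$ be the probability that $T$ separates $x,y$, so that $D(d)\leq\gamma J(d)=\gamma\,\EE\abs{\partial T}$. Vertices at distance $0$ are almost surely not separated, and identifying them does not increase $\gamma$. So we may assume that $d$ is a metric and $\abs V\geq2$. We will build an auxiliary graph from a hierarchy of clusterings of $(V,d)$, and split $T$ into its contours in that graph.

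\subsection{A clustering lemma}
As $d$ need not be doubling, the degrees in the auxiliary graph cannot be bounded. We control them on average, using a variant of the ball-growing method of Awerbuch \cite{Awe}. Fix a large integer $q$, and put $K=20q$. For a partition of the vertices of a graph into \emph{clusters}, let $\deg Q$ be the number of other clusters adjacent to the cluster $Q$, and $\rim Q$ the set of vertices of $Q$ having a neighbour outside $Q$. For a function $\varphi$ on the vertices write $\varphi(S)=\sum_{a\in S}\varphi(a)$.

\begin{lem}\label{cluster}
If $q$ is large enough, the following holds for every finite graph with vertex set $X$ and every $\varphi:X\to[1,\infty)$. There is a partition $\mathcal Q$ of $X$ into clusters, each containing a \emph{centre} within graph distance $4q$ of all its vertices, such that no two centres are adjacent and
\[\sum_{Q\in\mathcal Q}\varphi'(Q)\leq2\sqrt K\abs{\mathcal Q}+\frac{\varphi(X)}{2K}\,,\qquad\text{where}\quad\varphi'(Q):=\Bigl(1+\deg Q+\frac1K\sum_{a\in\rim Q}\varphi(a)^2\Bigr)^{1/2}.\]
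\end{lem}
\begin{proof}
Let $\eta=1/(12\sqrt K)$. As long as the remaining graph has a vertex $v$ and an integer $1\leq i<2q$ such that its balls satisfy
\[\varphi(B(v,i+1))\leq(1+\eta)\varphi(B(v,i-1))\,,\]
mark the vertices at distance $i$ or $i+1$ from $v$, make $B(v,i)$ an \emph{early} cluster with centre $v$, and delete it. The marked vertices, counted with multiplicity, have total weight at most $\eta\varphi(X)$. Both ends of an edge between an early cluster and a subsequent cluster are marked when the former is deleted. Therefore the rims of early clusters have total weight at most $\eta\varphi(X)$. Likewise, as $\varphi\geq1$, at most $\eta\varphi(X)$ adjacent pairs of clusters involve an early cluster. Let $\deg_1Q$ be the number of these pairs containing $Q$.

From now on take balls in the graph $G'$ left at the end, and put $g(v)=\varphi(B(v,1))$. Since the process has stopped, $\varphi(B(v,2q))\geq(1+\eta)^{q-1}g(v)$ for every vertex $v$ of $G'$. Repeatedly choose an unassigned vertex $v$ maximising $g$, and form a \emph{late} cluster with centre $v$ from the unassigned vertices of $B(v,4q)$. No two centres, early or late, are adjacent. The balls of radius $2q$ around late centres are disjoint, so
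\begin{equation}\label{late}
\sum_{v\text{ a late centre}}g(v)\leq(1+\eta)^{1-q}\varphi(X)\,.
\end{equation}
If $a$ is in the late cluster $Q$ with centre $v$, then both $\varphi(a)$ and the degree of $a$ in $G'$ are at most $g(a)\leq g(v)$. Hence
\[\varphi'(Q)\leq\sqrt{1+\deg_1Q}+\begin{cases}\varphi(\rim Q)/\sqrt K&\text{if $Q$ is early;}\\ \sqrt{2g(v)\varphi(Q)}&\text{if $Q$ is late with centre $v$.}\end{cases}\]
Sum over $Q$, using $\sqrt{1+x}\leq2\sqrt K+x/\sqrt K$, the Cauchy--Schwarz inequality and \eqref{late}. This gives
\[\sum_Q\varphi'(Q)\leq2\sqrt K\abs{\mathcal Q}+\Bigl(\frac{3\eta}{\sqrt K}+\sqrt2(1+\eta)^{(1-q)/2}\Bigr)\varphi(X)\,.\]
The first term in the bracket is $1/(4K)$. The second decays exponentially in $\sqrt q$, so it is also at most $1/(4K)$ for large $q$.
\end{proof}

\subsection{The auxiliary graph and its contours}
Choose $r_0>0$ smaller than every distance between distinct vertices, and let $r_k=K^kr_0$. Put $X_0=V$ and $\varphi_0=1$. Given $X_k$ and $\varphi_k$, let $G_k$ be the graph on $X_k$ joining points at distance at most $r_k$, and apply Lemma~\ref{cluster}. Let $X_{k+1}$ be the set of centres, and let $\varphi_{k+1}$ take the value $\varphi'(Q)$ at the centre of $Q$. Stop at the first $n$ with $\abs{X_n}=1$.

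The points of $X_k$ are pairwise more than $r_{k-1}$ apart, so $\abs{X_k}\leq2N_d(r_{k-1})$ for $k<n$. By Lemma~\ref{cluster}, $r_{k+1}\varphi_{k+1}(X_{k+1})\leq\frac12r_k\varphi_k(X_k)+2\sqrt Kr_{k+1}\abs{X_{k+1}}$. Summing, we obtain
\begin{equation}\label{total}
\sum_{k<n}r_k\varphi_k(X_k)\lesssim\sum_{k<n}r_k\abs{X_k}\lesssim D(d)\,.
\end{equation}

The auxiliary graph $\mathcal G$ has a node $(a,k)$ for each $a\in X_k$ and $0\leq k\leq n$, and two kinds of edges. A \emph{link} of level $k<n$ joins $(a,k)$ to its \emph{parent} $(v,k+1)$, where $v$ is the centre of the cluster of $G_k$ containing $a$. A \emph{rung} of level $k+1$ joins $(v,k+1)$ and $(v',k+1)$ whenever the clusters of $v$ and $v'$ are adjacent in $G_k$. Write $k(e)$ for the level of an edge $e$. The \emph{length} of an edge is the distance between the underlying points of $V$.

The links form a spanning tree. A link of level $k$ has length at most $4qr_k=r_{k+1}/5$, and a rung of level $k$ has length at most $(8q+1)r_{k-1}\leq r_k$. So the ends of a rung $f$ of level $k$ are adjacent in $G_k$, and their parents are equal or joined by a rung. This gives a cycle of three or four edges, the \emph{face} of $f$. Let $P(f)$ be the path of links joining the ends of $f$. The cycle formed by $f$ and $P(f)$ is the sum modulo $2$ of the faces of $f$ and of the rungs above it, so the faces generate the cycle space of $\mathcal G$.

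For the link $e$ from $(a,k)$ to its parent put $W(e)=\varphi_k(a)^2$. We claim that
\begin{equation}\label{load}
\sum_{f:\,e\in P(f)}r_{k(f)}\leq r_{k(e)}W(e)\,.
\end{equation}
For level $0$ the sum is empty. Let $e$ be the link from $(v,k+1)$ to its parent, where $v$ is the centre of $Q$, and suppose $e\in P(f)$. Either $f$ is one of the $\deg Q$ rungs at $(v,k+1)$, or the ends of $f$ have ancestors $(a,k)$ and $(a',k)$ with $a\in Q$ and $a'\notin Q$. In the second case these ancestors are joined by a rung, so $a\in\rim Q$, and the link from $(a,k)$ to its parent is in $P(f)$. Thus \eqref{load} follows by induction from the definition of $\varphi'$.
\medskip

A \emph{cut} of $\mathcal G$ is the set of edges leaving some set of nodes; equivalently, it is a set of edges meeting every face an even number of times. Declare two edges of a cut to be neighbours if they lie on a common face, and call the resulting connected components the \emph{contours} of the cut. On each face a contour contains all or none of the edges of the cut, so it is itself a cut. (This use of the cycle space is as in \cite{BB,Tim}.)

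For $S\subseteq V\setminus\{o\}$ let $\delta S$ be the cut leaving $\{(a,k)\mid a\in S\}$. Every cut containing no link of length $0$ is $\delta S$ for a unique such $S$. Let $\mathcal S$ be the family of non-empty $S$ for which $\delta S$ consists of a single contour. The contours of $\delta T$ are then $\delta S_1,\ldots,\delta S_m$ for some $S_j\in\mathcal S$, and $T=S_1\sd\cdots\sd S_m$. For $S\in\mathcal S$ define
\[\ell(S):=\sum_{\text{links }e\in\delta S}\log(3W(e))+\sum_{\substack{\text{rungs $f$ whose}\\\text{face meets }\delta S}}\ \sum_{e\in P(f)}\frac1{W(e)}\,,\qquad t(S):=\ell(S)+\gamma\abs{\partial S}\,.\]
Note that $t(S)$ is at least the number of links in $\delta S$, which is at least $1$. Proposition~\ref{decomp} follows from the next two lemmas on taking $w(S)=5\lceil t(S)\rceil$, since $\sum_{t\geq1}\ee^{4t}\ee^{-5t}<1$.

\begin{lem}
We have $\EE\sum_jt(S_j)\lesssim\gamma\,\EE\abs{\partial T}$.
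\end{lem}
\begin{proof}
The probability that an edge of $\mathcal G$ is in $\delta T$ equals its length. So the face of a rung $f$ meets $\delta T$ with probability at most $4Kr_{k(f)}$, and it meets at most one contour. Using \eqref{load} and then \eqref{total},
\[\EE\sum_j\ell(S_j)\leq\sum_{\text{links }e}Kr_{k(e)}\bigl(\log(3W(e))+4\bigr)\lesssim\sum_{k<n}r_k\varphi_k(X_k)\lesssim D(d)\leq\gamma\,\EE\abs{\partial T}\,.\]

It remains to show that $\EE\sum_j\abs{\partial S_j}\lesssim J(d)$. Fix $x\neq y$, and let $k\geq1$ be minimal with $d(x,y)\leq r_k/2$. The links leading from $(x,0)$ up to level $i$ have total length at most $r_i/4$, and likewise for $y$. If $k<n$, the ancestors of $x$ and $y$ at level $k$ are therefore equal or adjacent in $G_k$, and those at level $k+1$ are equal or joined by a rung. If $k\geq n$ we use the common ancestor at level $n$. In both cases $\mathcal G$ has a path from $(x,0)$ to $(y,0)$ of length at most $2r_{k+1}\leq4K^2d(x,y)$. Each $S_j$ separating $x,y$ accounts for a different edge of $\delta T$ on this path. So the expected number of such $j$ is at most $4K^2d(x,y)$. Multiply by $J(xy)$ and sum.
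\end{proof}

\begin{lem}
For every $x\in V$ and $t\geq1$, at most $\ee^{4t}$ sets $S\in\mathcal S$ satisfy $x\in S$ and $t(S)\leq t$.
\end{lem}
\begin{proof}
We first show that for each link $e_0$,
\begin{equation}\label{kraft}
\sum_{S\in\mathcal S:\,e_0\in\delta S}\ee^{-\ell(S)}\leq1\,.
\end{equation}
Select each link $e$ independently with probability $1/(3W(e))$. There is a unique cut $\Pi$ whose links are the selected ones: it contains a rung $f$ when $P(f)$ has an odd number of selected links. Let $E_S$ be the event that $\Pi$ agrees with $\delta S$ on the links of $\delta S$, and on $P(f)$ for every $f$ whose face meets $\delta S$. Then $\PP(E_S)\geq\ee^{-\ell(S)}$. The restriction of a cut to $P(f)$ determines its restriction to the face of $f$. So on $E_S$, the cut $\Pi$ contains $\delta S$ and agrees with it on every face that meets $\delta S$; in other words $\delta S$ is a contour of $\Pi$. As $e_0$ is in at most one contour of $\Pi$, the events $E_S$ with $e_0\in\delta S$ are disjoint, which proves \eqref{kraft}.

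Let $\mathcal F$ be the family to be counted, which we may assume is non-empty, and let $P$ be the path of links from $(x,0)$ to $(o,0)$. For each $S\in\mathcal F$ the set $\delta S\cap P$ has between $1$ and $t$ elements. Choose a maximal collection $S'_1,\ldots,S'_p\in\mathcal F$ for which these sets are disjoint. Along $P$ the function $\sum_i\one_{S'_i}$ goes from $p$ to $0$, changing by at most $1$ at each step. Since $\gamma\abs{\partial S'_i}\leq t$, Lemma~\ref{stairs} gives $p\leq\ee^{2t}$. By maximality, for every $S\in\mathcal F$ the cut $\delta S$ contains one of the at most $t\ee^{2t}$ links of $\bigcup_i\delta S'_i\cap P$. By \eqref{kraft}, each of these links serves at most $\ee^t$ members of $\mathcal F$. Hence $\abs{\mathcal F}\leq t\ee^{3t}\leq\ee^{4t}$.
\end{proof}

This proves Proposition~\ref{decomp}, and with it Theorem~\ref{main}.

\section{Percolation on a countable group}\label{secgroups}

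Since $\lc\leq\la_*\leq2\lc$, Theorem~\ref{groups} will follow from Theorem~\ref{main} once we show that $\alpha+\sigma\lesssim\gamma\lesssim\alpha+\sigma$.

\subsection{Lower bound}

\begin{proposition}
We have $\sigma\leq2\gamma$ and $\alpha\leq24\gamma$.
\end{proposition}
\begin{proof}
The first bound is a special case of Lemma~\ref{stairs}. For the second, let $L$ be a length function and write $v(r)=\abs{B(r)}$. We may assume $v(r)<\infty$ for some $r>0$, since otherwise $I(L)=0$. Call $R\in2^{\z}$ \emph{doubling} if $v(2R)\leq4v(R)<\infty$. All small $R\in2^{\z}$ are doubling, as $v$ is monotone and integer-valued.

For doubling $R$ put $u(x)=\max\{2R-L(x),0\}$ and $d(x,y)=\min\{L(x^{-1}y),u(x)+u(y)\}$. This is an admissible pseudometric with $J(d)\leq v(2R)\mu(L)$. For $r<R$, a maximal subset of $B(R)$ with pairwise distances greater than $r$ has at least $v(R)/v(r)$ points, and we may add to it one point outside $B(2R)$. So $N_d(r)\geq v(R)/v(r)$, and
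\[\int_0^R\frac{\mathrm dr}{v(r)}\leq\frac{D(d)}{v(R)}\leq4\gamma\mu(L)\,.\]
If there are arbitrarily large doubling $R$ we are done. Otherwise take the largest. Then $v(2^jR)\geq4^{j-1}v(R)$ for $j\geq1$, so $\int_R^\infty\mathrm dr/v(r)\leq5R/v(R)\leq5\int_0^R\mathrm dr/v(r)$.
\end{proof}

\subsection{Upper bound}

Assume $\alpha+\sigma<\infty$. Fix an admissible $d$ vanishing outside the finite set $\Lambda$, and a point $o\notin\Lambda$. Then $L(g):=\sum_xd(x,xg)$ is a length function with $\mu(L)=2J(d)$. So it suffices to prove that
\begin{equation}\label{goal}
D(d)\lesssim I(L)+\sigma\mu(L)\,.
\end{equation}
We do this by applying Proposition~\ref{lower} to a random weighted tree. The maximum of $L$ is $L_\infty:=2\sum_xd(x,o)$, and it is attained at all but finitely many $g$. Thus $B(r)$ is finite exactly when $r<L_\infty$. Let $H(r)$ be the subgroup generated by $B(r)$, and put $m(r)=r/\abs{B(r)}$. Note that $\sum_{r\in2^{\z}}m(r)\leq2I(L)$. We also use the standard fact that, for a finite symmetric set $A\ni1$ and an integer $q\geq1$,
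\begin{equation}\label{growth}
A^q=\langle A\rangle\quad\text{or}\quad\abs{A^q}\geq q\abs A/3\,,
\end{equation}
which follows by translating $A$ to every third point of a geodesic.

Choose $r_0\in2^{\z}$ smaller than every positive value of $L$. Given $r_i<L_\infty$, write $m_i=m(r_i)$ and $H_i=H(r_i)$, and let $r_{i+1}$ be the least $r\in2^{\z}$ greater than $r_i$ such that
\[m(r)\leq m_i/2\qquad\text{or}\qquad r/\abs{H_i}\geq8m_i\,.\]
Stop at the first $n$ with $r_n\geq L_\infty$. Since $r_i/\abs{H_i}\leq m_i$, minimality gives
\begin{equation}\label{sixteen}
r_{i+1}/\abs{H_i}\leq16m_i\,.
\end{equation}
Put $q_i=r_{i+1}/r_i$, $M=128I(L)$ and $w_i=\log(12q_iM/m_i)$.

\begin{lem}\label{weights}
We have $\sum_{i<n}m_iw_i\lesssim I(L)+\sigma\mu(L)$.
\end{lem}
\begin{proof}
We have $m(r)>m_i/2$ for all $r\in2^{\z}\cap[r_i,r_{i+1})$, and so $\sum_im_i\log q_i\lesssim I(L)$. It remains to bound $\sum_i\chi(m_i)$, where $\chi(x):=x\log(\ee M/x)$. This function is increasing on $(0,M]$, where it satisfies
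\begin{equation}\label{chi}
\sum_{j\geq0}\chi(2^{-j}x)\leq4\chi(x)\qquad\text{and}\qquad\chi(x)\leq ax+M\ee^{-a}\quad\text{for all }a\geq0\,.
\end{equation}

Call $i<n$ \emph{fresh} if $m_i\leq r_i/\abs{H(r_i/64)}$. The index $0$ is fresh. We claim that if $m_{i+1}>m_i/2$ then $i+1$ is fresh. Indeed, in this case $r=r_{i+1}$ satisfies $r\geq8m_i\abs{H_i}$. By \eqref{growth} with $A=B(r_i)$ and $q=\lceil3\abs{H_i}/\abs A\rceil$, we get $H_i\subseteq B(4m_i\abs{H_i})\subseteq B(r/2)$. The sets $H_iB(r/64)^j$ for $0\leq j\leq32$ are therefore nested unions of cosets of $H_i$ inside $B(r)$. But $\abs{B(r)}<2r/m_i\leq32\abs{H_i}$ by \eqref{sixteen}, so two consecutive ones coincide. Hence $H(r/64)\subseteq B(r)$, proving the claim.

Let $\mathcal H$ be the chain of finite subgroups $H(r_i/64)$ with $i$ fresh. For $H\in\mathcal H$ let $r_H$ be the largest corresponding $r_i$, and put $c_H=r_H/\abs H\leq64m(r_H/64)\leq M$. The sequence $m_i$ at least halves at each index that is not fresh. The fresh indices corresponding to $H$ satisfy $m_i\leq2^{-j}c_H$ for distinct values of $j\geq0$. So two applications of \eqref{chi} give $\sum_i\chi(m_i)\leq16\sum_H\chi(c_H)$.

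List $\mathcal H$ in increasing order of $\abs{\partial H}$. The $j$th subgroup satisfies $\log(j+1)\leq\sigma\abs{\partial H}$. Taking $a=2\log(j+1)$ in \eqref{chi}, we obtain $\sum_H\chi(c_H)\leq M+2\sigma\sum_Hc_H\abs{\partial H}$. Finally, as the $r_H$ are distinct powers of $2$,
\[\sum_Hc_H\abs{\partial H}=\sum_Hr_H\,\mu(\Gamma\setminus H)\leq\sum_Hr_H\,\mu\{g\mid L(g)>r_H/64\}\leq128\mu(L)\,.\qedhere\]
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
For $i<n$, let $\Gamma_i$ be the Cayley graph of $\Gamma$ with edges $\{x,xg\}$ for $g\in B(r_i)$; it may be disconnected. Let $Y_i$ and $Z_i$ be maximal sets with pairwise $\Gamma_i$-distances greater than $2$ and $2q_i$ respectively. We choose them greedily according to independent uniform labels on $\Gamma$, and use the same labels to break ties below, so that the whole construction is invariant in law under left multiplication. Since $B(r_i)$ contains at most one point of $Y_i$, and $B(r_i)^{q_i}$ at most one point of $Z_i$, invariance together with \eqref{growth} and \eqref{sixteen} gives
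\begin{equation}\label{density}
r_i\,\PP(1\in Y_i)\leq m_i\,,\qquad r_{i+1}\PP(1\in Z_i)\leq\frac{3r_{i+1}}{q_i\abs{B(r_i)}}+\frac{r_{i+1}}{\abs{H_i}}\leq19m_i\,.
\end{equation}

Define a tree on the disjoint union of $\Gamma,Y_0,Z_0,\ldots,Y_{n-1},Z_{n-1}$ and a root $o$ by choosing parents as follows.
\begin{enumerate}[(i)]
\item The parent of $x\in\Gamma$ is a point of $Y_0$ in $xH_0$. It is at $d$-distance $0$ from $x$.
\item If $y\in Y_i$ is within $\Gamma_i$-distance $3$ of $Z_i$, its parent is a nearest point of $Z_i$. Otherwise we take three steps along a shortest path from $y$ to $Z_i$, and choose as parent a point of $Y_i$ within two further steps.
\item The parent of $z\in Z_i$ is a point of $Y_{i+1}$ within $\Gamma_{i+1}$-distance $2$, or the root if $i=n-1$.
\end{enumerate}
Give weight $\log4$ to the edges in (i), and weight $w_i$ to those in (ii) and (iii), which we say have \emph{type} $i$. Each step within $Y_i$ reduces the distance to $Z_i$, which is at most $2q_i$. So a path to the root has at most $3q_i$ edges of type $i$. In percolation on the tree with $\la=1$, it contains a closed edge with probability at most $\frac14+\sum_i3q_i\ee^{-w_i}\leq\frac12$.

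Apply Proposition~\ref{lower} to the finite subtree joining $\Lambda$ to the root, with the pseudometric inherited from $d$. We obtain $D(d)\lesssim\sum_iw_i\Delta_i$, where $\Delta_i$ is the total $d$-length of the edges of type $i$. By invariance, the expected total length of the edges in (ii) is
\[\sum_g\PP(1\in Y_i\text{ and has parent }g)\sum_xd(x,xg)\leq5r_i\,\PP(1\in Y_i)\,.\]
Similarly the edges in (iii) contribute at most $2r_{i+1}\PP(1\in Z_i)$; for $i=n-1$ we use $\sum_xd(x,o)\leq r_n$. By \eqref{density}, $\EE\Delta_i\leq43m_i$, and Lemma~\ref{weights} gives \eqref{goal}.
\end{proof}

This completes the proof of Theorem~\ref{groups}.

\subsection{Two applications}

\begin{proof}[Proof of Corollary~\ref{tails}]
In both cases there is $c>0$ with $\tau(n)\geq c/n$ for all $n\geq1$. Then $\mu(L)=\int_0^\infty\mu(\Gamma\setminus B(r))\,\mathrm dr\geq cI(L)$ for every $L$, so $\alpha\leq1/c$. In a chain $H_1<\cdots<H_n$ of finite subgroups we have $\abs{H_n}\geq2^{n-1}$ and $\abs{\partial H_n}\geq\abs{H_n}\tau(\abs{H_n})\geq c$. In case (a) it follows that $\abs{\partial H_n}$ is at least a constant multiple of $\log(n+1)$, while in case (b) $n$ is bounded. Either way $\sigma<\infty$.
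\end{proof}

\begin{proof}[Proof of Corollary~\ref{counter}]
Let $n_j=2^{2^j}$, and let $e_1,e_2,\ldots$ be the standard generators of $\bigoplus\z_2$. Give mass $1$ to each of $\pm1\in\z$ and mass $1/n_j$ to $e_j$. We omit the normalising factor, which affects neither assertion.

Suppose a finite non-empty set $S$ meets $q$ cosets of $\z$, and write $a=\abs{\partial S}$. Then $a\geq2q$. Choose $j$ with $q<2^j\leq2q$. Each coset of $\langle e_1,\ldots,e_j\rangle$ contains at most $q$ points of $S$. So $S$ meets at least $\abs S/q$ of these cosets, and each of them contains an edge of $\partial S$ of weight at least $1/n_j\geq4^{-q}$. Thus $\abs S\leq aq4^q\leq(2\ee)^a$, and $\abs{\partial S}>\frac12\log\abs S$.

Now put $L(z,0)=\abs z$, and $L(z,h)=\max\{\abs z,n_{j-1}\}$ if the last non-zero coordinate of $h$ is the $j$th. This is a length function with $\mu(L)=2+\sum_{j\geq1}n_{j-1}/n_j<\infty$. For $n_{j-1}\leq r<n_j$ we have $\abs{B(r)}\leq3r2^j$, so
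\[I(L)\geq\sum_{j\geq1}\frac{\log(n_j/n_{j-1})}{3\cdot2^j}=\sum_{j\geq1}\frac{\log2}6=\infty\,.\]
Hence $\alpha=\infty$, and $\lc=\infty$ by Theorem~\ref{groups}.
\end{proof}

\section{Open problems}

Without transitivity, a network may have infinite clusters even though $\la_*=\infty$; for example, attach longer and longer finite paths to a binary tree. Theorem~\ref{main} does not characterise this weaker property.

\begin{problem}
Find a geometric condition on an arbitrary network that is equivalent to $\lc<\infty$.
\end{problem}

Our arguments concern bond percolation. When the degrees are unbounded, site percolation can behave differently; for instance the site analogues of the results of \cite{EST} fail \cite{Bas}.

\begin{problem}
Is there a version of \eqref{paths} that characterises uniform site percolation on locally finite graphs?
\end{problem}

\end{document}
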